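\documentclass[10pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\p{{\mathsf p}}
\def\L{{\mathcal L}}
\def\D{{\mathcal D}}
\def\I{{\mathcal I}}
\def\one{{\mathbf 1}}

\title[Four pencils, sums and quotients]{On the four-pencil problem and a sharp bound for sums and quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Two pencils of $n$ lines form a grid in the complex plane. Suppose that a positive proportion of its points lie on lines of both of two further pencils. We prove that the product of the sizes of these two pencils is at least $n^{3-o(1)}$, provided that the line through their centres avoids the first two centres. The exponent $3$ is best possible. In particular, $|A\pm B|\,|A/B|\geq n^{3-o(1)}$ for all $n$-element sets of complex numbers, and therefore $\max(|A\pm A|,|A/A|)\geq |A|^{3/2-o(1)}$. The proof combines pruning by popular rows and columns with the product formula.
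\end{abstract}

\maketitle

\section{Preface}

An $n\times n$ grid can always be covered by $n^2$ lines through a given point, and for special grids $O(n)$ lines suffice. We show that for two points the product of the numbers of lines needed is at least $n^{3-o(1)}$. Thus one cannot do substantially better than to choose the grid perfectly for one point and ignore the other.

The usual way to turn many coincidences into structure is the Balog--Szemer\'edi--Gowers theorem, which loses powers. Rudnev, Shkredov and Stevens \cite{RSS} avoid it by pruning a plane set to its popular abscissae or ordinates, and then working directly with the many representations of each surviving element. Their subject is the low-energy decomposition of Balog and Wooley \cite{BW}, and they do not consider pencils. A sharp exponent leaves no room for lost powers, and in the same spirit we avoid that theorem. Lemma \ref{l:fibre} extracts multiplicative structure from the lines of a pencil at no cost in the exponent. In Section \ref{s:prune} we prune a grid until every row and column is popular, which gives us control of every remaining point, including the one of largest height.

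Where \cite{RSS} applies an incidence theorem, we use heights. This part owes much to OpenAI's proof of the weak pinned distance theorem \cite{OAI}. The passage to a number field, the covering of pairs by cells at all places, and the use of an extremal configuration to make large subsets equidistributed are adapted from there. Random grids at the infinite places also appear in \cite{rank}. What is new is the link with pencils. If the grid is studied modulo a suitable random dilation, then the line of either pencil through a point $(a,b)$ nearly determines $a-b$. We show that this shared information amounts to at least $(1-o(1))\log n$.

\section{Introduction and main results}

A \emph{pencil} is a finite set of lines through one point of the complex projective plane, its centre. Let $\L_1,\dots,\L_4$ be pencils with distinct centres $P_1,\dots,P_4$. Call a point \emph{fourfold} if it lies on a line of each pencil and on no line joining two centres.

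\begin{question}\label{q}
Suppose that $|\L_1|,|\L_2|\leq n$ and that there are $\gg n^2$ fourfold points. How small can $|\L_3|\,|\L_4|$ be?
\end{question}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, whose dependence on parameters is shown by subscripts. Logarithms are natural. We put $A\pm B=\{a\pm b: a\in A,\ b\in B\}$ and $A/B=\{a/b: a\in A,\ b\in B\setminus\{0\}\}$.

Send the line $P_1P_2$ to infinity, so that the first two pencils form a grid $A\times B$. If all four centres are collinear, arithmetic progressions can make every pencil have size $O(n)$. Otherwise one centre is a finite point, say the origin. Taking $A=B$ to be a geometric progression then gives one pencil of size $O(n)$ and another of size at most $n^2$. So the answer is at most of order $n^3$.

The best known instance has one centre at infinity and the other at the origin, where the two sizes are $|A\pm B|$ and $|A/B|$. The argument of Elekes \cite{E} gives $|A\pm B|\,|A/B|\gg n^{5/2}$, and it extends to $\C$ by T\'oth's theorem \cite{To}. For two sets of positive reals, a recent theorem of Zhi \cite[Theorem 1.1]{Zhi} on convex images raises the exponent to $75/29$.

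For a single set of positive reals, the method of Solymosi \cite{So} gives $|A+A|^2|A/A|\gg|A|^4$, see Li and Shen \cite{LS}. Hence $\max(|A+A|,|A/A|)\gg|A|^{4/3}$. This method has been refined many times, mostly for products \cite{KS,RS,Cu,ZWZ}, and all the resulting exponents known to us stay close to $4/3$. For differences and quotients, Shakan \cite{Sh} obtained $13/10$, improving on Konyagin and Rudnev \cite{KR}.

Chang and Solymosi \cite{CS} introduced the formulation with pencils and proved a power gain for non-collinear centres. Alon, Ruzsa and Solymosi \cite{ARS} studied the case where only part of the grid is covered. For a positive proportion, their bound on the larger of the numbers of sums and quotients has exponent $14/11$. See also Roche-Newton and Warren \cite{RW}.

We answer Question \ref{q}, up to a factor $n^{o(1)}$, whenever the line $P_3P_4$ avoids the other centres. This includes four centres in general position, as well as sums and quotients.

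\begin{theorem}\label{t:main}
Let $\eps,\delta>0$. Suppose that the line $P_3P_4$ contains neither $P_1$ nor $P_2$, that $|\L_1|,|\L_2|\leq n$, and that there are at least $\delta n^2$ fourfold points. Then
$$
|\L_3|\,|\L_4|\gg_{\eps,\delta} n^{3-\eps}.
$$
\end{theorem}

\begin{corollary}\label{c:main}
Let $A,B\subset\C$ with $|A|=|B|=n\geq2$, and let $\eps>0$. For either sign,
$$
|A\pm B|\,|A/B|\gg_\eps n^{3-\eps},\qquad\text{so that}\qquad \max(|A\pm A|,\,|A/A|)\gg_\eps n^{3/2-\eps}.
$$
Also $|A/A|\,|(A+1)/(A+1)|\gg_\eps n^{3-\eps}$ and $|A/(A+1)|\gg_\eps n^{3/2-\eps}$.
\end{corollary}

The first inequality of the corollary is sharp for both arithmetic and geometric progressions. We do not claim that the exponent $3/2$ is optimal, and we do not treat the range of $o(n^2)$ fourfold points.

\subsection{Further results}

Theorem \ref{t:main} follows from a statement about individual grid points. For $c\in\C$ put
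$$
\phi_c(a,b)=\frac{a-c}{b-c},\qquad \phi_\infty(a,b)=a-b.
$$
The level sets of $\phi_c$ are the lines through a point of the diagonal $a=b$. Let $r_c(a,b)$ be the number of points of $A\times B$ at which $\phi_c$ takes the value $\phi_c(a,b)$.

\begin{theorem}\label{t:mult}
Let $c,c'\in\C\cup\{\infty\}$ be distinct, and let $A,B$ be disjoint $n$-element subsets of $\C\setminus\{c,c'\}$. For fixed $\eps>0$, all but $o(n^2)$ points of $A\times B$ satisfy
$$
r_c(a,b)\,r_{c'}(a,b)\leq n^{1+\eps}.
$$
The bound $o(n^2)$ is uniform in $A,B,c,c'$.
\end{theorem}

Take $c=\infty$ and $c'=0$. The theorem then splits almost all of the grid into two parts, one with at most $n^{5/2+\eps}$ pairs of equal differences and the other with at most $n^{5/2+\eps}$ pairs of equal quotients. This is an analogue for pairs of the decomposition of elements in \cite{BW,RSS}, where the exponent obtained in \cite{RSS} is $11/4$.

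\begin{remark}
The proof uses the line that the two pencils have in common. The lines $a+b=\mathrm{const}$ and the hyperbolas $ab=\mathrm{const}$ have none, and we do not obtain the exponent $3/2$ for sums and products. For $0\notin A$, Ruzsa's inequality $|A/A|\leq|AA|^2/|A|$ and Corollary \ref{c:main} give $|A+A|\,|AA|^2\gg_\eps|A|^{4-\eps}$.
\end{remark}

\subsection{Tools}

Apart from standard facts about entropy, heights \cite{BG} and logarithmic energy \cite{ST}, we use three results. The first is the inequality of Kaimanovich and Vershik \cite{KV}: for independent finitely supported random variables in an abelian group, Shannon entropy satisfies
\begin{equation}\label{kv}
H(X+Y+Z)-H(Y+Z)\leq H(X+Y)-H(Y).
\end{equation}
The second is the sunflower lemma of Erd\H os and Rado \cite{ER}: among more than $m!\,k^m$ sets of size $m$, there are $k$ whose pairwise intersections all coincide. The third concerns the absolute logarithmic Weil height $h$.

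\begin{theorem}[Bombieri--Zannier \cite{BZ}; see also \cite{BS}]\label{t:BZ}
There are absolute constants $c_1,C_1>0$ with the following property. For all nonzero algebraic $\mu,\mu'$, the equation $\mu\xi+\mu'\zeta=1$ has at most $C_1$ solutions in nonzero algebraic numbers with $h(\xi)+h(\zeta)\leq c_1$.
\end{theorem}

\section{Proof of Theorems \ref{t:main} and \ref{t:mult}}

We write $\p(X\mid Z)$ for the conditional probability of the observed value of $X$, given the observed value of $Z$. It is itself a random variable. The information density
$$
\imath(X;Y\mid Z)=\log\frac{\p(X,Y\mid Z)}{\p(X\mid Z)\,\p(Y\mid Z)}
$$
has mean $I(X;Y\mid Z)$. Since $\E e^{-\imath}\leq1$, its negative and positive parts satisfy
\begin{equation}\label{parts}
\E\,\imath_-\leq1,\qquad \E\,\imath_+\leq I+1.
\end{equation}

The next proposition is proved in Section \ref{s:key}. It says that $(a-b)x$, together with a suitable one of $a$ and $b$, nearly determines the other.

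\begin{proposition}\label{p:key}
Let $L\geq1$, $\eps>0$ and $n\geq n_0(L,\eps)$. Let $A,B\subset\C$ be disjoint nonempty sets of size at most $n$. Let $a,b,x$ be independent, where $a,b$ are uniform on $A,B$ and $x$ takes at most $n^L$ values, all nonzero. Put $y=(a-b)x$ and
$$
D=\min\Big\{\log\frac1{\p(b\mid a,y)},\ \log\frac1{\p(a\mid b,y)},\ \log n\Big\}.
$$
Then $\E D\leq\eps\log n$.
\end{proposition}

The following lemma takes the place of the Balog--Szemer\'edi--Gowers theorem. Its first step is a fibring calculation of the kind used by Gowers, Green, Manners and Tao \cite{GGMT}. A related structural result in $\mathbb F_2^n$ is due to Cohen \cite{Co}.

\begin{lemma}\label{l:fibre}
Let $X,Y$ be independent finitely supported random variables in an abelian group, and suppose that $Z=X+Y$ takes $N$ values. For each integer $J\geq1$ there is a random variable $T$, independent of $(X,Y)$ and taking at most $N^{2^J}$ values, such that
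$$
H(Y+T\mid Z)-H(T)\leq H(Z)/J.
$$
\end{lemma}

\begin{proof}
Let $h_j$ be the entropy of a sum of $j$ independent copies of $Z$, and put $d_j=h_{j+1}-h_j\geq0$. For $l\geq1$, let $U,U',V$ be sums of $l$, $l$ and $l-1$ copies of $Z$, all independent of each other and of $(X,Y)$. Set
$$
\Delta_l=H(Y+U\mid Z,\,U+U')-H(U\mid U+U').
$$
The variables $Y+U$ and $X+U'$ are independent, and their sum is $Z+U+U'$. So the first term is at most
$$
H(Y+U\mid Z+U+U')=H(Y+U)+H(X+U')-h_{2l+1}.
$$
The second term equals $2h_l-h_{2l}$. By \eqref{kv},
$$
H(Y+U)-h_l\leq h_l-H(X+V),\qquad H(X+U')-h_l\leq H(X+V)-h_{l-1}.
$$
Hence $\Delta_l\leq d_{l-1}-d_{2l}$. Summed over $l=2^j-1$ with $1\leq j\leq J$, these bounds telescope to at most $d_0=H(Z)$. So $\Delta_l\leq H(Z)/J$ for some $l<2^J$. Now let $T$ be $U$ conditioned on a suitable value of $U+U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
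Let $g=(a,b)$ be uniform on $A\times B$, and put $u=\phi_c(g)$, $u'=\phi_{c'}(g)$. Since $a\neq b$, the pair $(u,u')$ determines $g$. Therefore
\begin{equation}\label{dens}
\log n-\imath(u;u')=\log\frac{r_c(g)\,r_{c'}(g)}n.
\end{equation}

Fix $J$. If $c$ is finite, apply Lemma \ref{l:fibre} in the group $\C^*$ with $X=(a-c)^{-1}$ and $Y=b-c$, so that $Z=1/u$, and obtain $T$. If $c=\infty$, put $T=1$. Define $T'$ from $c'$ in the same way, with $g,T,T'$ independent. Let $x=TT'$ and $y=(a-b)x$. Then $x$ takes at most $n^L$ values, where $L=2^{J+2}$.

For finite $c$ we have $a-b=(u-1)(b-c)$. Applying \eqref{kv} for each value of $u$ gives
$$
I(g;y\mid u)=H((b-c)TT'\mid u)-H(TT')\leq H((b-c)T\mid u)-H(T)\leq\frac{2\log n}J.
$$
For $c=\infty$ the left side is zero. The same bound holds for $I(g;y\mid u')$.

Next, $\imath(g;y)=\imath(a;y)+\log n+\log\p(b\mid a,y)$, and likewise with $a$ and $b$ exchanged. So
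$$
(\log n-\imath(g;y))_+\leq D+\imath(a;y)_-+\imath(b;y)_-+\imath(g;y)_-.
$$
Finally, since $g$ and $(u,u')$ determine each other, expanding the definitions gives
$$
\imath(u;u')=\imath(g;y)-\imath(g;y\mid u)-\imath(g;y\mid u')+\imath(u;u'\mid y).
$$
By \eqref{parts} and Proposition \ref{p:key}, the positive part of \eqref{dens} has mean at most $(4/J+o(1))\log n$. As $J$ is arbitrary, the mean is $o(\log n)$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:main}]
We may assume that $n$ is large. Choose coordinates in which $\L_1$ is vertical, $\L_2$ is horizontal, and $P_3P_4$ is the diagonal. Then $P_3,P_4$ correspond to distinct $c,c'$. Every fourfold point $(a,b)$ has $a\neq b$ and $a,b\notin\{c,c'\}$.

Colour the numbers that occur as coordinates red or blue at random. For some colouring, at least $\delta n^2/4$ fourfold points have a red abscissa and a blue ordinate. These points lie in a grid $A\times B$, which we enlarge to satisfy the hypotheses of Theorem \ref{t:mult}.

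At most $\delta n^2/16$ of them have $r_c<\delta n^2/(16|\L_3|)$, and at most $\delta n^2/16$ have $r_{c'}<\delta n^2/(16|\L_4|)$. Only $o(n^2)$ are exceptional in Theorem \ref{t:mult}. Any remaining point gives
$$
\frac{\delta^2n^4}{256\,|\L_3|\,|\L_4|}\leq n^{1+\eps},
$$
which proves the theorem.

For the corollary, note that only $O(n)$ grid points lie on lines joining centres. For the first bound, take as $P_3,P_4$ the origin and the point at infinity of the line $a\pm b=0$. For the last two bounds, take $B=A$ and the centres $(0,0),(-1,-1)$ and $(0,-1),(-1,0)$ respectively.
\end{proof}

\section{Proof of Proposition \ref{p:key}}\label{s:key}

Suppose that the proposition fails. Then for some $\eta>0$ there is a sequence of examples with $n\to\infty$ and $\E D\geq3\eta\log n$. From now on, implied constants may depend on $\eta$ and $L$. The symbol $o(\cdot)$ refers to this sequence and is uniform in the points considered. A subset of $A$ or $B$ is \emph{dense} if its relative size is $\gg1$. Every statement below also holds with $A$ and $B$ exchanged.

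We may assume that $A$, $B$ and the values of $x$ lie in a number field $K$. Indeed, let $\Omega$ consist of $0$, the elements of $A\cup B$, and the values of $x$ and $y$. Take the $\mathbb Q$-algebra generated by $\Omega$ and the inverses of the nonzero elements of $\Omega-\Omega$. Its quotient by a maximal ideal is a number field. The quotient map is injective on $\Omega$, so it does not change $D$.

\subsection{Popular rows and columns}\label{s:prune}

A \emph{rectangle} is a set $Q=A_Q\times B_Q\subseteq A\times B$. If $Q$ is nonempty, define $D_Q$ in the same way as $D$, with $(a,b)$ uniform on $Q$ and with the same $x$ and $n$. Let $\D(Q)$ be its mean.

Replace $A\times B$ by a rectangle that maximises $\D(Q)-\eta\log|Q|$. Write $\D=\E D$ for the new grid, and put $\alpha_Q=|A_Q|/|A|$, $\beta_Q=|B_Q|/|B|$. Then
\begin{equation}\label{extr}
\D\geq\eta\log n,\qquad \D(Q)\leq\D-\eta\log\frac1{\alpha_Q\beta_Q}\quad\text{for every nonempty }Q.
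\end{equation}
Since $\D\leq H(b\mid a,y)\leq\log|B|$, we have $|B|\geq n^\eta$, and similarly $|A|\geq n^\eta$.

Let $\p(B_Q\mid a,y)$ denote the conditional probability of the event $b\in B_Q$. Restricting to $Q$ divides $\p(b\mid a,y)$ by this quantity. Thus, on $Q$,
\begin{equation}\label{restr}
D_Q\geq D-\log\frac1{\p(B_Q\mid a,y)}-\log\frac1{\p(A_Q\mid b,y)}.
\end{equation}
For each fixed $a$, summing over the values of $y$ gives
\begin{equation}\label{share}
\E\Big[\frac1{\p(B_Q\mid a,y)}\ \Big|\ a,\ b\in B_Q\Big]\leq\frac1{\beta_Q}.
\end{equation}
By Jensen's inequality, \eqref{extr}, \eqref{restr} and \eqref{share} imply
\begin{equation}\label{upper}
\E[D\mid Q]\leq\D+\log\frac1{\alpha_Q\beta_Q}.
\end{equation}

Call $a_0\in A$ \emph{popular for} $B'\subseteq B$ if $\E[D\mid\{a_0\}\times B']\geq\frac\eta2\log n$.

\begin{lemma}\label{l:pop}
Every element of $A$ is popular for $B$. If $B'\subseteq B$ is dense, then all but $o(|A|)$ elements of $A$ are popular for $B'$.
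\end{lemma}

\begin{proof}
The complement of $Q$ is the disjoint union of $(A\setminus A_Q)\times B$ and $A_Q\times(B\setminus B_Q)$. Let $q_1,q_2$ be their densities. Applying \eqref{upper} to both gives
$$
\E[D\mid Q]\geq\D-\frac{q_1\log(1/q_1)+q_2\log(1/q_2)}{\alpha_Q\beta_Q},
$$
where $0\log(1/0)=0$. If $Q=\{a_0\}\times B$, then $q_2=0$ and $q_1\log(1/q_1)\leq\alpha_Q$, so the right side is at least $\D-1$.

In general the numerator is at most $1$. Take $B_Q=B'$, and let $A_Q$ be the set of elements that are not popular for $B'$. If it is nonempty, we get $\alpha_Q\beta_Q\ll1/\log n$.
\end{proof}

\subsection{Heights and small cells}

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\mathbb Q$ at the place below $v$. We write $\int dv$ for the sum over places with weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and $\|f\|=\int|f|\,dv$. The archimedean weights sum to $1$. For $z\neq0$ put $\ell_z(v)=\log|z|_v$. Then
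$$
h(z)=\int\log^+|z|_v\,dv,\qquad \int\ell_z\,dv=0,\qquad \|\ell_z\|=2h(z).
$$
We also use $h(1/z)=h(z)$, $h(zz')\leq h(z)+h(z')$ and $h(z\pm z')\leq h(z)+h(z')+\log2$. Define
$$
W=1+\max h\Big(\frac{z-z'}{z-z''}\Big),
$$
where the maximum is over distinct $z,z',z''\in A\cup B$. An affine change of variable affects neither $W$ nor $D$. So we may assume that $0,1\in A\cup B$. Then $h(z)\leq W$ and $h(z-z')\leq3W$ on $A\cup B$.

For each $v$ and each $t\in\mathbb R$, partition $K$ into \emph{cells} as follows. If $v$ is non-archimedean, the cells are the closed discs of radius $e^{-t}$. If $v$ is archimedean, embed $K$ in $\C$ and use a grid of squares of diameter $e^{-t}$, rotated and translated uniformly at random. Write $z\sim z'$ if the two points share a cell.

We have $\P(z\sim z')=\psi_v(e^t|z-z'|_v)$, where $\psi_v(s)=0$ for $s>1$ and $\psi_v(s)=1-O(s)$. The number $c_v=\int_{-\infty}^0(1-\psi_v(e^t))\,dt$ is zero at the finite places and equals an absolute constant $c_0$ at the infinite ones. A shift of the variable $t$ gives, for $z\neq z'$,
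\begin{equation}\label{cells}
\int_0^\infty\P(z\sim z')\,dt-\int_{-\infty}^0\P(z\not\sim z')\,dt=-\log|z-z'|_v-c_v.
\end{equation}
Put
$$
w(z)=\int\!\!\int_{-\infty}^0\P(z\not\sim0)\,dt\,dv.
$$
Then $w(z)\leq h(z)+c_0\leq W+c_0$ on $A\cup B$.

We now define a measure $\lambda$ on a family of labelled rectangles. In the first two items below, the measure is the product of $dv$, $dt$, the law of the grid, and counting measure on the rectangles listed. In the third it is $ds$.
\begin{enumerate}
\item For $t>0$, take $(A\cap C)\times(B\cap C)$ for each cell $C$. These are the \emph{near} rectangles.
\item For $t<0$, take $(A\cap C)\times(B\cap C)$ for each cell $C$ not containing $0$, and also $\{a:a\not\sim0\}\times\{b:b\not\sim0\}$.
\item For $0<s<W+c_0$, take $\{a:w(a)<s\}\times B$ and $A\times\{b:w(b)<s\}$.
\end{enumerate}
Call the rectangles of the last two kinds \emph{auxiliary}. Each point of $A\cup B$ lies in a side of auxiliary rectangles of total measure $O(W)$. Note that
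$$
\one[a\not\sim b]=\one[a\not\sim0]+\one[b\not\sim0]-\one[a\not\sim0,\ b\not\sim0]-\one[a\sim b,\ b\not\sim0].
$$
Integrate \eqref{cells} over $v$ and use the product formula. It follows that the rectangles of the first two kinds that contain $(a,b)$ have measure $w(a)+w(b)-c_0$. Adding the third kind, we get
\begin{equation}\label{cover}
\lambda\{Q:(a,b)\in Q\}=W^*:=2W+c_0\qquad\text{for every }(a,b)\in A\times B.
\end{equation}

Set $\kappa=\exp(-\sqrt{\log n})$. Let $R(a,b)$ be the measure of the near rectangles that contain $(a,b)$ and have $\alpha_Q\beta_Q\leq\kappa$.

\begin{lemma}\label{l:rare}
The mean of $R$ on $A\times B$ is $o(W)$.
\end{lemma}

\begin{proof}
We first localise $x$ and $y$ by region growing, as in \cite{LR}. Form the bipartite graph on the values of $x$ and the values of $y$, with each edge $(x,y)$ weighted by its probability. It has $N\leq2n^{L+2}$ vertices.

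Choose a vertex $z_0$, and let $f(j)$ be $1/N$ plus the weight of the edges inside the ball of radius $j$ about $z_0$. There is $j\ll\log^2n$ with $f(j+1)\leq(1+1/\log n)f(j)$. Remove this ball and repeat in the remaining graph. The edges joining different balls have total weight at most $2/\log n$.

For a vertex $z$ in the ball with centre $z_0$, put $G_z=|\ell_{z/z_0}|$. Adjacent vertices have a quotient of height at most $3W$, so $\|G_z\|\ll W\log^2n$. Apart from an event of probability $2/\log n$, the vertices $x$ and $y$ lie in the same ball, and then
\begin{equation}\label{dom}
|\ell_{a-b}|\leq G_x+G_y\quad\text{at every place.}
\end{equation}

Given $(a,b)$, choose a rectangle $Q\ni(a,b)$ with law $\lambda/W^*$, independently of $x$. This is possible by \eqref{cover}. Conditionally on $Q$, the point $(a,b)$ is uniform on $Q$. Let $\theta=(\log n)^{-3}$. We claim that
\begin{equation}\label{claim}
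\P\big(\p(B_Q\mid a,y)<\theta^2\big)\ll1/\log n.
\end{equation}
Here $\p$ is computed in the original grid, with $Q$ treated as fixed. A near rectangle containing $(a,b)$ has $t\leq-\log|a-b|_v$. So when \eqref{dom} holds, the event in \eqref{claim} falls under one of three cases.

(a) We have $\beta_Q\geq\theta$ and $\p(B_Q\mid a,y)<\theta^2$. By \eqref{share} and Markov's inequality, this has probability at most $\theta$.

(b) We have $\beta_Q<\theta$, and $Q$ is either auxiliary or near with $t\leq2G_x(v)$. For fixed $(a,x)$, such rectangles with $a\in A_Q$ have measure $O(W\log^2n)$. For each of them, $b\in B_Q$ with probability less than $\theta$. So this case has probability $O(\theta\log^2n)$.

(c) The rectangle $Q$ is near, $t\leq2G_y(v)$, and $\p(B_Q\mid a,y)<\theta^2$. For fixed $(a,y)$, such rectangles with $a\in A_Q$ have measure $O(W\log^2n)$. For each of them, $b\in B_Q$ with conditional probability less than $\theta^2$. So this case has probability $O(\theta^2\log^2n)$.

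This proves \eqref{claim}, and the same bound holds for $\p(A_Q\mid b,y)$. Since $D\leq\log n$ and $D_Q\geq0$, inequality \eqref{restr} now gives
$$
\E\,\D(Q)=\E\,D_Q\geq\D-O(\log\log n).
$$
Comparing with \eqref{extr}, we find $\E\log(1/(\alpha_Q\beta_Q))\ll\log\log n$. Hence $\P(\alpha_Q\beta_Q\leq\kappa)=o(1)$, and the lemma follows.
\end{proof}

\subsection{Equidistribution}

The next estimate uses the standard regularisation of logarithmic energy; compare Favre and Rivera-Letelier \cite{FRL}.

\begin{lemma}\label{l:local}
Let $z_1,\dots,z_{2k}\in K^*$ be distinct, and let $\sigma_i=\pm1$ have sum zero. For a place $v$, put
$$
d_i=\min\Big\{1,\ |z_i|_v,\ \min_{j:\,\sigma_j\neq\sigma_i}|z_i-z_j|_v\Big\},\qquad \Phi(t)=\sum_i\sigma_i\one[\log|z_i|_v\leq t].
$$
Then
$$
\frac12\int\Phi^2\,dt\leq-\sum_{i\neq j}\sigma_i\sigma_j\log|z_i-z_j|_v+\sum_i\log\frac1{d_i}+O(k\log2k),
$$
where the last term is absent for non-archimedean $v$.
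\end{lemma}

\begin{proof}
Suppose first that $v$ is non-archimedean. Put $m_{ij}=\max(|z_i-z_j|_v,d_i,d_j)$. Because $\sum\sigma_i=0$,
$$
-\sum_{i,j}\sigma_i\sigma_j\log m_{ij}=\int\sum_C\Big(\sum_{i:\ z_i\in C,\ d_i\leq e^t}\sigma_i\Big)^2dt,
$$
where $C$ runs over the closed discs of radius $e^t$. The disc about $0$ contributes $\Phi(t)^2$, since $d_i\leq|z_i|_v$. On the left, $m_{ii}=d_i$ and $m_{ij}\geq|z_i-z_j|_v$, with equality when the signs are opposite. The bound follows.

Now let $v$ be archimedean. Let $\mu_i$ be the uniform probability measure on the circle of radius $d_i/(4k)$ about $z_i$, and put $\mu=\sum\sigma_i\mu_i$. Write $\I(\mu,\mu')=-\iint\log|z-z'|\,d\mu(z)\,d\mu'(z')$. Then $\I(\mu_i,\mu_i)=\log(4k/d_i)$. For $i\neq j$, subharmonicity gives $\I(\mu_i,\mu_j)\leq-\log|z_i-z_j|$. Equality holds when the signs are opposite, because the two discs are then disjoint. So $\I(\mu,\mu)$ is bounded by the right side of the required inequality.

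The form $\I$ is rotation invariant, and it is nonnegative on compactly supported signed measures of finite energy and total mass zero. Hence $\I(\mu,\mu)\geq\I(\bar\mu,\bar\mu)$, where $\bar\mu$ is the average of $\mu$ over rotations about $0$. By Jensen's formula,
$$
\I(\bar\mu,\bar\mu)=-\iint\log\max(|z|,|z'|)\,d\mu(z)\,d\mu(z')=\int\tilde\Phi^2\,dt,
$$
where $\tilde\Phi(t)=\mu\{\log|z|\leq t\}$. Finally, $\Phi-\tilde\Phi$ is a sum of $2k$ functions, each bounded by $1$ and supported on an interval of length at most $1/k$. So $\int(\Phi-\tilde\Phi)^2\,dt\leq4k$, which completes the proof.
\end{proof}

Put $k=\lceil\kappa^{-2}\rceil=n^{o(1)}$. Given $a_0\in A$ and a set $F\subseteq(A\cup B)\setminus\{a_0\}$, let $\nu_F(v,t)$ be the proportion of $z\in F$ with $\log|a_0-z|_v\leq t$.

\begin{lemma}\label{l:equi}
There are $0<\tau=o(1)$ and $B^*\subseteq B$ with $|B\setminus B^*|=o(|B|)$ such that, for every $a_0\in A$ and all $k$-element sets $F,F'\subseteq B^*$,
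$$
\iint(\nu_F-\nu_{F'})^2\,dt\,dv\leq\tau W.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:rare} and Markov's inequality, we can choose $B^*$ so that the mean of $R(\cdot,b)$ over $A$ is $o(W)$, uniformly for $b\in B^*$. By averaging, some $k$-element set $S\subseteq A\setminus\{a_0\}$ satisfies $\sum_{S\times(F\cup F')}R=o(k^2W)$.

Fix $b\in F$. By \eqref{cells},
$$
\int\max_{a\in S}\log^+\frac1{|a-b|_v}\,dv\leq c_0+\lambda\{Q\text{ near}:\ b\in B_Q,\ A_Q\cap S\neq\emptyset\}.
$$
Among these rectangles, those with $\alpha_Q\beta_Q\leq\kappa$ have measure at most $\sum_{a\in S}R(a,b)$. The others have $\alpha_Q>\kappa$, so by \eqref{cover} their measure is at most $W^*/\kappa$. The same estimate holds for fixed $a\in S$, with the maximum taken over $b\in F$.

Apply Lemma \ref{l:local} to the points $a_0-z$, with sign $+1$ for $z\in F$ and $-1$ for $z\in S$, and integrate over $v$. The first sum on the right vanishes by the product formula. Since $h(a_0-z)\leq3W$, we obtain
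$$
\iint(\nu_F-\nu_S)^2\,dt\,dv\ll\frac1{k^2}\sum_{S\times F}R+\frac W{k\kappa}+\frac{\log2k}k=o(W).
$$
The same holds for $F'$, and the triangle inequality gives the lemma.
\end{proof}

\subsection{Conclusion of the proof}

We now use the many representations that popularity provides.

\begin{lemma}\label{l:rigid}
Let $B'\subseteq B$ be dense, and let $a_0\in A$ be popular for $B'$. Then there is a dense set $B''\subseteq B'$ such that
$$
h\Big(\frac{a_0-b}{a_0-b'}\Big)=o(W)\qquad\text{for all }b,b'\in B''.
$$
\end{lemma}

\begin{proof}
Put $B_0=B'\cap B^*$. Since $D\leq\log n$, we have $\E[D\mid\{a_0\}\times B_0]\geq\frac\eta3\log n$. Let $u$ be uniform on $U=a_0-B_0$ and independent of $x$. By \eqref{share} and Jensen's inequality, $H(u\mid ux)\geq\frac\eta4\log n$. Equivalently,
$$
H(ux)-H(x)\leq H(u)-\tfrac\eta4\log n.
$$
Fix an integer $m\geq4(L+1)/\eta$. For independent copies $u_1,\dots,u_m$ of $u$, inequality \eqref{kv} gives
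$$
H(u_1\cdots u_m)\leq H(x)+m\big(H(ux)-H(x)\big)\leq mH(u)-\log n.
$$
So the logarithm of the number of representations of $u_1\cdots u_m$ has mean at least $\log n$. It never exceeds $m\log n$. Hence a proportion at least $1/(2m)$ of the tuples in $U^m$ have a product with at least $\sqrt n$ representations.

Call a number \emph{$j$-rich} if it is the product of each of $k$ tuples in $U^j$, any two of which differ in every coordinate. Regard an $m$-tuple as the set of pairs $(i,u_i)$. If $k$ tuples with the same product form a sunflower, then deleting their common coordinates leaves a rich product. So for each value of the product, at most $m!\,k^m=n^{o(1)}$ tuples have no rich subproduct. It follows that for some $j\leq m$, a proportion $\gg1$ of the tuples in $U^j$ have a $j$-rich product.

Fixing their last $j-1$ coordinates suitably, we obtain a dense set $B''\subseteq B_0$ for which every quotient in the statement has the form $\Pi/\Pi'$ with $\Pi,\Pi'$ both $j$-rich. It remains to show that $\|\ell_\Pi-\ell_{\Pi'}\|=o(W)$.

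Take the $k$ tuples for $\Pi$ and the $k$ tuples for $\Pi'$. Their $i$th coordinates form sets $a_0-F_i$ and $a_0-F_i'$, where $F_i,F_i'\subseteq B^*$ have $k$ elements each. Define the size of a tuple at $v$ to be $\max_i|\ell_{u_i}(v)|$. For $0<q<1$, let $M_q(v)$ be the least $M\geq0$ such that at most $2kq$ of the $2k$ tuples have size greater than $M$.

The integral $\int_0^1M_q(v)\,dq$ is the mean size at $v$, so $\int_0^1\|M_q\|\,dq\ll W$. Hence there is $q\in[\sqrt\tau,1/4]$ with
$$
q\|M_q\|\ll\frac W{\log(1/\tau)},\qquad\text{and in particular}\qquad\|M_q\|\ll\frac W{\sqrt\tau}.
$$

Fix $v$, write $M=M_q(v)$, and replace each $\ell_{u_i}(v)$ by the nearest point of $[-M,M]$. In each family, this alters a proportion at most $2q\leq1/2$ of the tuples. Every unaltered tuple of the first family has sum $\ell_\Pi(v)$, so $|\ell_\Pi(v)|\leq jM$. Therefore the mean of the truncated sums in this family is within $4qjM$ of $\ell_\Pi(v)$. That mean equals
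$$
\sum_{i\leq j}\Big(M-\int_{-M}^M\nu_{F_i}(v,t)\,dt\Big).
$$
The same applies to $\Pi'$. Subtract, integrate over $v$, and use the Cauchy--Schwarz inequality with Lemma \ref{l:equi}. This gives
$$
\|\ell_\Pi-\ell_{\Pi'}\|\leq8qj\|M_q\|+j\big(2\|M_q\|\,\tau W\big)^{1/2}\ll\frac W{\log(1/\tau)}+\tau^{1/4}W=o(W).\qedhere
$$
\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{p:key}]
Take any $a_0\in A$. By Lemma \ref{l:pop} it is popular for $B$, so Lemma \ref{l:rigid} gives a dense set $B_1$. Next take $a_1\neq a_0$ that is popular for $B_1$, and obtain a dense set $B_2\subseteq B_1$. The conclusion of Lemma \ref{l:rigid} is affine invariant, so we may now normalise $a_0=0$ and $a_1=1$.

Fix $b'\in B_2$. For every $b\in B_2$, the numbers
$$
\xi=\frac b{b'},\qquad\zeta=\frac{1-b}{1-b'}
$$
have height $o(W)$ and satisfy $b'\xi+(1-b')\zeta=1$. Both coefficients and both unknowns are nonzero, because $A$ and $B$ are disjoint. If $W$ were bounded along a subsequence, this would contradict Theorem \ref{t:BZ}, since $|B_2|\to\infty$. So $W\to\infty$.

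Call a number \emph{low} if its height is $o(W)$. Since $W\to\infty$, a bounded number of field operations on low numbers produces a low number. For $b\neq b'$ we have $\xi\neq\zeta$ and $b'=(1-\zeta)/(\xi-\zeta)$. So every element of $B_2$ is low.

More generally, suppose that $z_1\neq z_2$ and $\chi=(z-z_1)/(z-z_2)$ are all low. Then $z=(z_1-\chi z_2)/(1-\chi)$ is low. We use this three times, together with Lemmas \ref{l:pop} and \ref{l:rigid}.

First, all but $o(|A|)$ elements of $A$ are popular for $B_2$, and these are therefore low. Second, every $b\in B$ is popular for $A$. The dense subset of $A$ that Lemma \ref{l:rigid} attaches to $b$ contains two low elements, so every element of $B$ is low. Third, every element of $A$ is popular for $B$, and hence is low as well.

The definition of $W$ now gives $W=o(W)$, a contradiction.
\end{proof}

\end{document}
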